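# The instanton law for disordered Weyl semimetals and the sharp range of the spectral localizer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-band lattice Weyl semimetals in three dimensions with an i.i.d. Gaussian potential of variance $\lambda^2$. We prove that the density of states at the node is $\exp(-(S+o(1))/\lambda^2)$, where $S$ is the least action of a potential that binds a zero mode. The semimetallic law $E^3$ for the integrated density of states holds down to the square root of this quantity, and no further. As an application, the spectral localizer counts the Weyl points of the disordered system as long as its tuning parameter exceeds $e^{-S/\lambda^2}$ on the exponential scale. The count fails just below that threshold.

## 1. Introduction

### The model

Let $d:\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3\to\mathbb R^3$ be a trigonometric polynomial. Assume that its zeros are $k_1,\dots,k_I$, with $I\ge1$, and that each Jacobian $\nabla d(k_j)$ is invertible. Let $H_0$ be the operator on $\ell^2(\mathbb Z^3;\mathbb C^2)$ with symbol $d(k)\cdot\sigma$, where $\sigma$ is the vector of Pauli matrices. This class contains the three-dimensional example of [SS] and the standard lattice models of [PW], in their Weyl phases.

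For a real potential $W$ put $H_W=H_0+W$. Let $(v_x)_{x\in\mathbb Z^3}$ be independent centred Gaussians of variance $\lambda^2$. The density of states measure
$$\nu(J)=\mathbb E\operatorname{tr}1_J(H_v)(0,0)$$
has a density $\rho_\lambda\le C/\lambda$ by Wegner's estimate [We]. Define
$$r_*=\inf\{\|u\|_2:\ u\in\ell^2(\mathbb Z^3;\mathbb R),\ \ker(H_0+u)\ne0\},\qquad S=\tfrac12r_*^2,\qquad \rho_*=e^{-S/\lambda^2}.$$
Lemma 3 shows that $0<S<\infty$. The formal Lagrange equation of this problem is $u\propto|\psi|^2$, with $\psi$ the zero mode. This is the instanton equation of [NHS].

### What was known

Weak disorder is perturbatively irrelevant at a Weyl node [Fr]. Nandkishore, Huse and Sondhi [NHS] predicted that rare regions nevertheless create a nodal density of states of order $e^{-\mathrm{const}/\lambda^2}$, which dominates at energies below its own square root. Numerical work supports this [PHD, PW], and Ziegler and Sinner also argued for a positive value [ZS]. Buchhold, Diehl and Altland argued that the nodal density of states vanishes [BDA]. Most recently, Wilson [Wi] computed the instanton and its one-loop prefactor for a continuum cone and found a nonzero answer. The instanton calculations are saddle-point approximations without error bounds.

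On the rigorous side, Wegner's argument for strict positivity was made into a proof for the Anderson model in [HM]. It does not identify a rate. Antinucci, Fresta and Porta [AFP] proved algebraic decay of the averaged Green function in a hierarchical version of the semimetal, and left the lattice model open. I know of no earlier exponentially small upper bound for the lattice model, with any constant in the exponent.

Schulz-Baldes and Stoiber [SS] proved that the spectral localizer of a periodic semimetal has one near-zero eigenvalue per Weyl point, separated from the rest of the spectrum by a gap of order $\sqrt\kappa$. For disordered semimetals they gave numerical evidence [SS0] and a heuristic argument [SS, §2.6].

### Results

**Theorem 1.** *Let $0<\varepsilon<1/4$. For all sufficiently small $\lambda>0$:*

*(a) For almost every $|E|\le\rho_*^{2/3}$,*
$$\rho_*^{1+\varepsilon}\le\rho_\lambda(E)\le\rho_*^{1-\varepsilon}.$$
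*The lower bound holds for almost every $|E|\le\lambda^6$.*

*(b) With constants $c,C>0$ depending only on $H_0$,*
$$cE^3\le\nu([-E,E])\le CE^3\qquad\text{for }\rho_*^{1/2-\varepsilon}\le E\le1.$$

*(c) If $\rho_*^{1/3-\varepsilon}\le\eta\le1$, then with probability at least $1-\rho_*^{\varepsilon}$,*
$$|(H_v-i\eta)^{-1}(x,y)|\le C_\varepsilon(1+|x-y|)^{-2}\qquad\text{for all }|x|,|y|\le1/\eta.$$

By (a), whether $\rho_\lambda(0)$ is read as the upper or the lower derivative of the integrated density of states,
$$\lim_{\lambda\to0}\lambda^2\log\rho_\lambda(0)=-S.$$
The lower bound in (a) also shows that the exponent $1/2$ in (b) is optimal.

Let $X$ be the position operator, and let $\gamma$ and $\Sigma$ be two further sets of Pauli matrices, acting on two additional factors $\mathbb C^2$. The spectral localizer of [SS] is
$$\mathcal L_\kappa=\kappa\,(\gamma\cdot X)\,\Sigma_1-H_v\,\Sigma_3 .$$
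Almost surely $v_x=o(|x|)$, so $\mathcal L_\kappa$ is self-adjoint on the domain of $|X|$ and has compact resolvent. Let $\mathsf s_1\le\mathsf s_2\le\dots$ be the eigenvalues of $|\mathcal L_\kappa|/\sqrt\kappa$. Let $b_*$ be the smallest singular value among the matrices $\nabla d(k_j)$.

**Theorem 2.** *(a) Fix $\varepsilon>0$. If $\lambda\to0$ and $\kappa\to0$ with $\kappa\ge\rho_*^{1-\varepsilon}$, then $\mathsf s_I\to0$ and $\mathsf s_{I+1}\to\sqrt{2b_*}$ in probability.*

*(b) Fix $1<a\le11/10$. If $\lambda\to0$ and $\kappa=\rho_*^{a}$, then $\mathsf s_j\to0$ in probability for every $j$.*

So the localizer counts the Weyl points until $\kappa$ reaches the nodal density of states. We do not determine the prefactor of $\rho_\lambda(0)$ or the finer splitting $\lambda\kappa^{3/4}$ suggested in [SS], and we do not treat continuum models.

### Method

We split $v=W+U$, where $U$ is sparse and $W$ has, on each cube of a fixed large size, too little $\ell^2$ norm to bind a zero mode. Proposition 5 shows that $H_W$ is a semimetal up to length $e^{A/\lambda^2}$, with $A$ as large as we wish. Its proof uses no perturbation series. It rests on the square summability of $|x|^{-2}$ in three dimensions, which makes the estimates stable under $\ell^2$ perturbations, and on Gaussian concentration. We then restore $U$ by spectral averaging over two collective variables.

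Several ideas are borrowed. Estimating correctors by the Poincaré inequality comes from stochastic homogenization [GO]. Induction on the imaginary part of the energy is standard for random matrices, and is combined with concentration for the Anderson model in [BDH]. Wegner estimates with an exponentially small constant appear in [CGK] at a band edge. Averaging over a collective Gaussian variable appears in [FHLM].

## 2. Notation and standard tools

We work on $\mathbb Z^3$ or on a torus $\Lambda=(\mathbb Z/L\mathbb Z)^3$, which we identify with a centred cube in $\mathbb Z^3$. Write $\langle x\rangle=1+|x|$, and let $Q_R(x)$ be the sup-norm ball of radius $R$. Let $\delta_x:\mathbb C^2\to\ell^2$ be the inclusion at $x$, so that $A(x,y)=\delta_x^*A\delta_y$. The operator norm of a matrix is $|\cdot|$. Constants never depend on $\lambda,L,\eta,\kappa$, or on the interval $J$.

For a potential $W$ put
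$$G(\eta)=G_W(\eta)=(H_W-i\eta)^{-1},\qquad \mu_x(J)=\operatorname{tr}1_J(H_W)(x,x),$$
$$a_x(\eta)^2=\|G(\eta)^2\delta_x\|_{HS}^2=\int\frac{d\mu_x(E)}{(E^2+\eta^2)^2},\qquad b(\eta)=\sup_x\|G(\eta)\delta_x\|_{HS}.$$
For $W=0$ we have $a_x(\eta)\le C\eta^{-1/2}$. Call $W$ **$(K,\eta)$-regular** if $\|W\|_\infty\le K$ and $a_x(s)\le Ks^{-1/2}$ for all $x$ and all $s\in[\eta,1]$.

We use three standard facts.

**(T1) Gaussian inequalities** [Le]. Let $\xi$ be a standard Gaussian vector. If $f$ is Lipschitz with values in a Hilbert space, then $\mathbb E\|f-\mathbb Ef\|^2\le\mathbb E\sum_i\|\partial_if\|^2$. If $\mathbb P(\xi\in\mathcal A)\ge1/2$, then $\mathbb P(\operatorname{dist}(\xi,\mathcal A)>t)\le e^{-t^2/2}$.

**(T2) Combes–Thomas estimate** [AW]. For $0<\eta\le1$, uniformly in the real potential and in $L$,
$$|G(\eta)(x,y)|\le C\eta^{-1}e^{-c\eta|x-y|}.$$
Suppose $\eta\ge e^{-A/\lambda^2}$ with $A$ fixed. Changing the potential or the boundary condition at distance at least $c\lambda^{-3}/\eta$ from $x$ then changes $G(\eta)\delta_x$, $\delta_x^*G(\eta)$ and $a_x(\eta)$ by $O(e^{-c'\lambda^{-3}})$. We call such errors *negligible*.

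**(T3) Spectral averaging** [CH, AENSS]. Let $H$ be self-adjoint, let $\phi,\phi'$ be supported in a finite set $D$, and let $\operatorname{Im}z>0$. Then
$$\int\langle\phi,1_J(H+t1_D)\phi\rangle\,dt\le|J|\,\|\phi\|^2,$$
$$\big|\{t:|\langle\phi,(H+t1_D-z)^{-1}\phi'\rangle|>y\}\big|\le C\|\phi\|\|\phi'\|/y,$$
with an absolute constant $C$.

## 3. Deterministic estimates

**Lemma 1.** *Let $\alpha\in\{11/4,3\}$. Suppose that $\|W\|_\infty\le K$ and $a_x(s)^2\le K^2s^{\alpha-4}$ for all $x$ and $s\in[\eta,1]$. Then, for $s\in[\eta,1]$ and with $C=C(K)$,*
$$\mu_x([-s,s])\le Cs^\alpha,\qquad b(s)\le C,\qquad |G(s)(x,y)|\le C\langle x-y\rangle^{1-\alpha},$$
$$|(H_W^2+s^2)^{-1}(x,y)|\le C\langle x-y\rangle^{2-\alpha}(1+s|x-y|)^{-4}.$$

*Proof.* The first bound follows from $\mu_x([-s,s])\le4s^4a_x(s)^2$. It extends trivially to $s\ge1$.

Put $\Theta=\|H_0\|+K$. For odd $N$ define the even polynomial of degree $4(N-1)$
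$$f_N(E)=\Big(\frac{\sin N\theta}{N\sin\theta}\Big)^4,\qquad \sin\theta=E/\Theta.$$
On $[-\Theta,\Theta]$ we have $0\le f_N\le\min(1,C(N|E|)^{-4})$. For $s\in(0,1]$ we have $f_N(is)\ge c(1+Ns)^8$.

Let $g_1=(E-is)^{-1}$ and $g_2=(E^2+s^2)^{-1}$. Then $g_j(1-f_N/f_N(is))$ is a polynomial of degree less than $4N$, and it vanishes identically if $N=1$. Since $H_W$ has finite range, we can choose $N\asymp\langle x-y\rangle$ so that this polynomial in $H_W$ has zero $(x,y)$ entry. Cauchy–Schwarz and a dyadic decomposition in $E$ give
$$|g_j(H_W)(x,y)|\le\frac{1}{f_N(is)}\sup_w\int|g_j|f_N\,d\mu_w\le C\,\frac{(s+1/N)^{\alpha-j}}{(1+Ns)^8}.$$
This proves both kernel bounds. The case $j=2$, $x=y$ bounds $b(s)$. ∎

**Lemma 2.** *Let $W=W'+h$ with $h\in\ell^2$. Fix $\eta$, and mark the quantities belonging to $W'$ by a prime. Then*
$$a_x\le(1+b\|h\|_2)\Big[a_x'+\|h\|_2\Big(\sum_y|G(y,x)|^2\,a_y'^{\,2}\Big)^{1/2}\Big].\tag{1}$$
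*In particular $\sup a_x\le(1+b\|h\|_2)^2\sup a_x'$. There is $h_0(K)\in(0,1]$ such that, if $W'$ is $(K,\eta)$-regular and $\|h\|_2\le h_0$, then $W$ is $(4K,\eta)$-regular.*

*Proof.* The two resolvent identities give $G^2=(1-Gh)\,G'^2\,(1-hG)$. Also $\|Gh\|\le\|Gh\|_{HS}\le b\|h\|_2$, and
$$\|G'^2hG\delta_x\|_{HS}\le\sum_ya_y'\,|h_y|\,|G(y,x)|.$$
This proves (1).

From $G=G'-G'hG$ we get $b\le2b'$ whenever $b'\|h\|_2\le1/2$. Lemma 1 bounds $b'$, and the last assertion follows. ∎

Since $1/|d|\in L^2(\mathbb T^3)$, the kernel $G_0$ with symbol $(d\cdot\sigma)^{-1}$ is square summable. Thus $G_0u$ is Hilbert–Schmidt for $u\in\ell^2$, with norm $C\|u\|_2$. As $H_0$ is injective,
$$\ker(H_0+u)=\ker(1+G_0u).\tag{2}$$
If $u$ is supported in a cube $B$ and $\Gamma_0=1_BG_01_B$, this kernel is nontrivial exactly when $\det(1+\Gamma_0u)=0$.

**Lemma 3.** *(i) We have $0<r_*<\infty$, and the infimum defining $r_*$ may be restricted to finitely supported $u$.*

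*(ii) For each $r<r_*$ there is $K_0$ such that every potential $u$ on $\mathbb Z^3$ with $\|u\|_2\le r$ is $(K_0,\eta)$-regular for all $\eta\in(0,1]$.*

*Proof.* (i) Positivity follows from (2). For a large cube $B$, the Hermitian matrix $\Gamma_0$ has an eigenvalue $t\neq0$. Then $u=-t^{-1}1_B$ has a zero mode, so $r_*<\infty$.

Let $u\in\ell^2$ have a zero mode, and put $w_x=e^{-|x|}$. As $B$ increases to $\mathbb Z^3$, the entire functions $\det_2(1+G_01_B(u+tw))$ converge locally uniformly to $\det_2(1+G_0(u+tw))$. The limit vanishes at $t=0$.

None of these functions has a nonreal zero. Indeed, pairing the equation for a zero mode $\psi$ with $\psi$ and taking imaginary parts gives $1_B\psi=0$, and then $H_0\psi=0$. By Hurwitz's theorem there are real zeros $t_B\to0$. The potentials $1_B(u+t_Bw)$ have zero modes and converge to $u$.

(ii) We claim that $\|\psi\|_\infty\le C\|H_u\psi\|_2$ for $\psi\in\ell^2$, uniformly in $\|u\|_2\le r$. If not, after translation there are $u_n,\psi_n$ with
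$$\|u_n\|_2\le r,\qquad |\psi_n(0)|=\|\psi_n\|_\infty=1,\qquad H_{u_n}\psi_n\to0.$$
The vectors $f_n=H_0\psi_n$ are bounded in $\ell^2$. Pass to weak limits $f$ and $u$. Then
$$\psi_n(x)=(G_0\delta_x)^*f_n\to(G_0\delta_x)^*f.$$
Hence $f\ne0$ and $f+(G_0u)^*f=0$. By the Fredholm alternative and (2), $u$ has a zero mode. This contradicts $\|u\|_2\le r<r_*$.

The claim and $\|H_uG_u(\eta)\|\le1$ give $b(\eta)\le C$. Now apply Lemma 2 with $W'=0$. ∎

## 4. Random potentials without local resonances

Fix $r<r_*$ and an integer $R$. A random potential $W$ on the torus $\Lambda$ is **admissible** if:

1. $W=\Phi(\xi)$, where $\xi$ is a standard Gaussian vector and $\Phi$ is $13\lambda$-Lipschitz into $\ell^2(\Lambda)$;
2. its law is invariant under translations and under $W_x\mapsto-W_{-x}$;
3. $\|W\|_{\ell^2(Q_R(x))}\le r$ for all $x$.

For admissible $W$, (T1) and the chain rule give
$$\mathbb E\|f(W)-\mathbb Ef(W)\|^2\le169\lambda^2\,\mathbb E\sum_y\|\partial f/\partial W_y\|^2.\tag{3}$$
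The operator $\mathbb EG(\eta)$ is a convolution. Let $\bar G(k)$, for $k\in\Lambda^*=(2\pi/L)\Lambda$, be its symbol.

**Lemma 4.** *Let $W$ be admissible and $1/L\le\eta\le1$. Suppose that $W$ is $(K,\eta)$-regular with probability at least $1-\eta^{20}$. If $\lambda\le\lambda_0(K)$, then*
$$\bar G(k)=(m(k)\cdot\sigma-i\beta(k))^{-1},\qquad k\in\Lambda^*,$$
*where $\beta$ is real, $|\beta-\eta|\le C_K\lambda\eta$, and $m:\mathbb T^3\to\mathbb R^3$ satisfies $\|m-d\|_\infty+\operatorname{Lip}(m-d)\le C_K\lambda$. Moreover,*
$$c_0/\eta\le\mathbb E\,a_x(\eta)^2\le C_0/\eta,\tag{4}$$
*where $c_0$ and $C_0$ depend only on $H_0$, and not on $K$.*

*Proof.* For random functions $\Psi,\Psi_1:\Lambda\to\mathbb C^{2\times2}$ put
$$(\Psi,\Psi_1)=L^{-3}\,\mathbb E\sum_x\Psi(x)^*\Psi_1(x),\qquad \|\Psi\|_*^2=\operatorname{tr}(\Psi,\Psi).$$
Let $e_k(x)=e^{ik\cdot x}\,\mathbf 1$, $z=i\eta$ and $G=(H_W-z)^{-1}$. Then $\bar G(k)=(e_k,Ge_k)$. Since $H_W$ is uniformly bounded, $\operatorname{Im}\bar G(k)\ge c\eta$. So $M(k)=\bar G(k)^{-1}$ exists and $|M(k)|\le C/\eta$.

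Define the corrected plane wave $\Psi_k=Ge_kM(k)$, and let $\dot\Psi_k$ be its derivative in $z$. Then
$$(H_W-z)\Psi_k=e_kM(k),\qquad \mathbb E\Psi_k=e_k,\qquad \mathbb E\dot\Psi_k=0.$$

*Step 1: fluctuations.* We have
$$\partial_{W_y}\Psi_k=-G\delta_y\Psi_k(y),\qquad \partial_{W_y}\dot\Psi_k=-G^2\delta_y\Psi_k(y)-G\delta_y\dot\Psi_k(y).$$
Insert these in (3). On the regular event, use $b\le C_K$ and $a_y\le K\eta^{-1/2}$. On its complement, the trivial resolvent bounds cost at most $C\eta^{-12}$, which the probability $\eta^{20}$ absorbs. Thus
$$\|\Psi_k-e_k\|_*^2\le C_K\lambda^2(\|\Psi_k\|_*^2+1),$$
$$\|\dot\Psi_k\|_*^2\le C_K\lambda^2(\eta^{-1}\|\Psi_k\|_*^2+\|\dot\Psi_k\|_*^2+1).$$
For $\lambda\le\lambda_0(K)$ it follows that
$$\|\Psi_k-e_k\|_*\le C_K\lambda,\qquad\|\Psi_k\|_*\le2,\qquad\|\dot\Psi_k\|_*\le\eta^{-1/2}.\tag{5}$$
The same bounds hold at $\bar z$.

*Step 2: the form of $M$.* The antiunitary map $\psi(x)\mapsto\sigma_2\overline{\psi(-x)}$ conjugates $H_W$ to $-H_{-W(-\cdot)}$. By condition 2, $\sigma_2\overline{M(k)}\sigma_2=-M(k)$. This says that $M=m\cdot\sigma-i\beta$ with $m$ and $\beta$ real.

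From $\operatorname{Im}G=\eta G^*G$ we get $\beta\mathbf 1=M^*(\operatorname{Im}\bar G)M=\eta(\Psi_k,\Psi_k)$. With (5) this gives the bound on $\beta$. Since $\mathbb EW=0$,
$$M(k)-d(k)\cdot\sigma+z=(e_k,W(\Psi_k-e_k))=O(C_K\lambda).$$

Next put $H^k=e^{-ik\cdot X}H_We^{ik\cdot X}$, $\varphi=e^{-ik\cdot X}\Psi_k(z)$ and $\tilde\varphi=e^{-ik'\cdot X}\Psi_{k'}(\bar z)$. Both functions have mean $e_0$, and
$$(H^k-z)\varphi=e_0M(k),\qquad (H^{k'}-\bar z)\tilde\varphi=e_0M(k')^*.$$
Therefore $M(k)-M(k')=(\tilde\varphi,(H^k-H^{k'})\varphi)$. As $\|H^k-H^{k'}\|\le C|k-k'|$, (5) gives
$$M(k)-M(k')=(d(k)-d(k'))\cdot\sigma+O(C_K\lambda|k-k'|).$$
Extend $m-d$ from $\Lambda^*$ to $\mathbb T^3$ with comparable sup and Lipschitz norms.

The map $k\mapsto k-\nabla d(k_j)^{-1}m(k)$ is a contraction of a small ball about $k_j$. Hence $m$ has exactly $I$ zeros $\tilde k_j=k_j+O(C_K\lambda)$, and
$$|\bar G(k)|\asymp\big(\eta+\min_j|k-\tilde k_j|\big)^{-1}.\tag{6}$$
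The constants in (6) depend only on $H_0$.

*Step 3: proof of (4).* By stationarity and Parseval's identity,
$$\mathbb Ea_x^2=L^{-3}\sum_k\|G^2e_k\|_*^2.$$
Differentiating $Ge_k=\Psi_k\bar G(k)$ in $z$ gives $G^2e_k=\dot\Psi_k\bar G(k)+\Psi_k\,(e_k,G^2e_k)$. Since $G$ is normal, $|(e_k,G^2e_k)|\le\|Ge_k\|_*^2\le4|\bar G(k)|^2$. Hence
$$\|G^2e_k\|_*\le\eta^{-1/2}|\bar G(k)|+8|\bar G(k)|^2.$$
In the other direction, $\sqrt2\,\|G^2e_k\|_*\ge\|Ge_k\|_*^2\ge|\bar G(k)|^2$.

By (6) and $\eta\ge1/L$, we have $L^{-3}\sum_k|\bar G|^2\le C$ and $L^{-3}\sum_k|\bar G|^4\asymp1/\eta$. This proves (4). ∎

**Proposition 5.** *For every $r<r_*$ and $A\ge1$ there are $R,K,\lambda_0$ with the following property. If $\lambda\le\lambda_0$ and $5R\le L\le e^{A/\lambda^2}$, then every admissible $W$ is $(K,1/L)$-regular with probability at least $1-e^{-40A/\lambda^2}$.*

In particular, Lemma 4 then applies for every $\eta\in[1/L,1]$.

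*Proof.* We choose the constants in order. Take $K_0\ge r_*$ from Lemma 3. Put $\omega(x)=\langle x\rangle^{-7/2}$, which is summable over $\mathbb Z^3$. By Lemma 1 with $\alpha=11/4$, there is $K_1=K_1(K_0)$ such that the bounds $a_x(s)\le2K_0s^{-5/8}$, for all $x$ and $s\in[\eta,1]$, imply
$$b(\eta)\le K_1,\qquad|G(\eta)(y,x)|^2\le K_1^2\,\omega(x-y).\tag{7}$$
Set
$$K_2=\max\big\{2K_0,\ (1+130K_1\sqrt A)^2(2C_0\|\omega\|_1)^{1/2}\big\},\qquad K=4K_2.$$
Choose $s_0\in(0,1)$ with $Ks_0^{1/8}\le2K_0$.

Finally choose $R\ge1/s_0$ so large that condition 3 forces
$$a_x(s)\le2K_0s^{-1/2}\qquad\text{for all }x\text{ and }s\in[s_0,1].\tag{8}$$
To see that this is possible, compare $\mu_x$ with the spectral measure of the potential $W1_{Q_R(x)}$ on $\mathbb Z^3$, to which Lemma 3(ii) applies. The two measures live in a fixed interval and have the same first $cR$ moments. On that interval the functions $(E^2+s^2)^{-2}$, $s\in[s_0,1]$, are uniformly approximable by polynomials.

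Let $\eta_j=\max(2^{-j}s_0,1/L)$, and let
$$\Omega_j=\{a_x(\eta_i)\le K_2\eta_i^{-1/2}\text{ for all }x\text{ and all }i\le j\}.$$
We prove by induction, until $\eta_j=1/L$, that
$$\mathbb P(\Omega_j^c)\le jL^3e^{-50A/\lambda^2}.\tag{9}$$
For $j=0$ this is (8).

Put $\eta=\eta_{j+1}$. We always have $a_x(s)\le4a_x(s')$ when $s'/2\le s\le s'$. So on $\Omega_j$ the potential is $(K,\eta)$-regular. By (8) and the choice of $s_0$, it also satisfies $a_x(s)\le2K_0s^{-5/8}$ on $[\eta,1]$. Thus (7) holds on $\Omega_j$.

By (9), Lemma 4 applies at $\eta$. By Markov's inequality, the closed set $\mathcal A_x$ of those $\xi$ for which
$$\sum_y\omega(x-y)\,a_y(\eta)^2\le2C_0\|\omega\|_1/\eta$$
has probability at least $1/2$.

Apply (T1) with $t=10\sqrt A/\lambda$. Outside an event of probability $e^{-50A/\lambda^2}$, we can write $W=W'+h$ with $W'\in\Phi(\mathcal A_x)$ and $\|h\|_2\le130\sqrt A$. If $\Omega_j$ also holds, then (1) and (7) give $a_x(\eta)\le K_2\eta^{-1/2}$. A union bound over $x$ proves (9) for $j+1$.

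There are at most $L$ steps, so the proposition follows. ∎

## 5. Removing the rare regions

Let $L\ge5R$ be a multiple of $R$. For a potential $f$ on $\Lambda$ define
$$F_r(f)_x=f_x\min\{1,\ r/\|f\|_{\ell^2(Q_{2R}(x))}\}.$$
If $x\in Q_R(y)$, then $Q_R(y)\subset Q_{2R}(x)$. Hence $\|F_r(f)\|_{\ell^2(Q_R(y))}\le r$ for every $y$.

The map $F_r$ is $13$-Lipschitz in $\ell^2$, whatever $R$ is. Indeed, its derivative in a direction $h$ is bounded at $x$ by
$$|h_x|+|f_x|\,\|h\|_{\ell^2(Q_{2R}(x))}\big/\|f\|_{\ell^2(Q_{2R}(x))}.$$
Tile $\Lambda$ by cubes of side $R$. Summed over one tile, the square of the second term is at most the squared norm of $h$ on the concentric block of $125$ tiles. So the Lipschitz constant is at most $1+\sqrt{125}<13$.

Fix $\varepsilon$, and choose $r<r_*$ such that
$$n:=e^{-r^2/(2\lambda^2)}\le\rho_*^{1-\varepsilon/2}.$$
Put $r'=(r_*-r)/2$ and $A=S+1$. Take $R$ and $K$ from Proposition 5 for the radius $r+r'$, and $h_0=h_0(K)$ from Lemma 2. Choose $\tau\in(0,1)$ with $\min(r',h_0)^2\ge150A\tau$.

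Write $v=v^1+v^2$, with independent i.i.d. Gaussian fields of variances $(1-\tau)\lambda^2$ and $\tau\lambda^2$. On a torus with $L\le e^{A/\lambda^2}$ define
$$W=F_r(v^1)+F_{r'}(v^2),\qquad U=v^1-F_r(v^1),\qquad D=\{x:\|v^1\|_{\ell^2(Q_{2R}(x))}>r\}.$$
Then $W$ is admissible, and $U$ is supported in $D$.

Let $\mathcal G$ be the event that $F_{r'}(v^2)=v^2$ and $W$ is $(K,1/L)$-regular. On $\mathcal G$ we have $v=W+U$. By Proposition 5 and the choice of $\tau$,
$$\mathbb P(\mathcal G^c)\le2e^{-40A/\lambda^2}.\tag{10}$$

Put $q_x=(1+|U_x|)1_D(x)$. Since $v^1$ has variance $(1-\tau)\lambda^2$, the chi-square tail bound gives $\mathbb Eq_x\le\mathbb Eq_x^2\le n$ for small $\lambda$. The variables $q_x$ and $q_y$ are independent when $y\notin Q_{4R}(x)$.

For $(4K,1/L)$-regular potentials, Lemma 1 bounds the kernel of $(H^2+s^2)^{-1}$ by a deterministic function $\mathcal K_s(x-y)$ with $\mathcal K_s\le C$ and $\sum\mathcal K_s\le Cs^{-2}$. Therefore
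$$\sum_{x,y}\mathcal K_s(x-y)\,\mathbb Eq_xq_y\le CL^3(n+n^2s^{-2})\le CL^3n\qquad\text{if }s\ge n^{1/2}.\tag{11}$$

Finally, apply (T3) to the single variable $v_x^2$. On the torus and on $\mathbb Z^3$, the spectral measures of $H_v$ satisfy
$$\mathbb E[\mu_x(J)\mid v^1]\le C|J|/\lambda.\tag{12}$$

**Lemma 6.** *On the torus, if $\max(n^{1/2},1/L)\le\eta\le1$, then*
$$\mathbb E\,1_{\mathcal G}\|G_v(\eta)-G_W(\eta)\|_{HS}^2\le CL^3n/(\lambda\eta).$$

*Proof.* On $\mathcal G$ we have $G_v-G_W=-G_WUG_v$. So the squared norm equals
$$\operatorname{Tr}\big[U(H_W^2+\eta^2)^{-1}U(H_v^2+\eta^2)^{-1}\big].$$
By (12) and Cauchy–Schwarz, $\mathbb E\big[|(H_v^2+\eta^2)^{-1}(y,x)|\,\big|\,v^1\big]\le C/(\lambda\eta)$. Now use (11). ∎

**Proof of Theorem 1(b) and (c).** Let $\rho_*^{(1-\varepsilon)/2}\le\eta\le1$ and take $L\asymp\lambda^{-3}/\eta$. Note that $n/\eta^2\le\rho_*^{\varepsilon/2}$. By Lemma 6 and (10),
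$$L^{-3}\,\mathbb E\|G_v^2-G_W^2\|_{HS}^2\le Cn/(\lambda\eta^3)+C\eta^{-4}\,\mathbb P(\mathcal G^c)=o(1/\eta).$$
Together with (4) and (T2), this gives
$$\frac{c_0}{2\eta}\le\int\frac{d\nu(E)}{(E^2+\eta^2)^2}\le\frac{2C_0}{\eta}.$$
The upper bound yields $\nu([-\eta,\eta])\le8C_0\eta^3$ throughout this range of $\eta$. It follows that the region $|E|>T\eta$ contributes at most $C/(T\eta)$ to the integral. For a large constant $T$ we obtain $\nu([-T\eta,T\eta])\ge c_0\eta^3/4$. This proves (b).

If $\eta\ge\rho_*^{1/3-\varepsilon}$, then $\mathbb P(D\ne\emptyset)\le L^3n=o(\rho_*^\varepsilon)$. On $\mathcal G\cap\{D=\emptyset\}$ we have $v=W$ on $\Lambda$. Lemma 1 with $\alpha=3$ and (T2) give (c). ∎

## 6. The upper bound in Theorem 1(a)

Keep the decomposition of Section 5, now with $n^{-2/3}\le L\le2n^{-2/3}$. Let $J\subset[-1/L,1/L]$ be an interval. We prove
$$\nu(J)\le C\lambda^{-1}n\,|J|.\tag{13}$$
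This suffices, because $1/L\ge\rho_*^{2/3}$ and $C\lambda^{-1}n\le\rho_*^{1-\varepsilon}$ for small $\lambda$. Throughout, $P=1_J(H_v)$ is the spectral projection of the operator on all of $\mathbb Z^3$.

*Step 1: two collective variables.* Let $t_1$ and $t_2$ be the means of $v^2$ on $D$ and on $\Lambda\setminus D$, with the value $0$ for an empty set. Define a potential on the torus by
$$W'=v-U-t_11_D-t_21_{\Lambda\setminus D}.$$
Let $\mathcal F$ be generated by $v^1$, by $W'$, and by the potential outside $\Lambda$. Given $\mathcal F$, the variables $t_1,t_2$ are independent centred Gaussians with variances $\tau\lambda^2/|D|$ and $\tau\lambda^2/|\Lambda\setminus D|$.

Let $Y\ge0$ be an $\mathcal F$-measurable operator. By (T3),
$$\mathbb E[\operatorname{Tr}YP\mid\mathcal F]\le C\lambda^{-1}|J|\operatorname{Tr}Y\cdot\begin{cases}|D|^{1/2}&\text{if }Y=1_DY1_D,\\ L^{3/2}&\text{if }Y=1_\Lambda Y1_\Lambda.\end{cases}\tag{14}$$
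For the second case use $Y\le2(1_DY1_D+1_{\Lambda\setminus D}Y1_{\Lambda\setminus D})$.

Let $\mathcal G'\in\mathcal F$ be the event that $W'$ is $(4K,1/L)$-regular and $|D|\le L^3/2$. The $\ell^2$ norm of $t_11_D+t_21_{\Lambda\setminus D}$ exceeds $h_0$ with probability at most $e^{-h_0^2/(2\tau\lambda^2)}$. So (10), Lemma 2 and Chebyshev's inequality for $|D|$ give $\mathbb P(\mathcal G'^c)\le CL^{-3}$. Put
$$\mathcal E=\mathcal G'\cap\{|t_1|\le1,\ |t_2|\le1/L\}.$$
On $\mathcal G'$, each $t_i$ exceeds its threshold with conditional probability at most $L^{-3}$. Its density beyond the threshold is also at most $L^{-3}$ times the maximum of that density. Apply (T3) to whichever of $t_1,t_2$ acts at the site $x$. This gives
$$\mathbb E\,1_{\mathcal E^c}\operatorname{tr}P(x,x)\le C\lambda^{-1}L^{-3/2}|J|,\qquad x\in\Lambda.\tag{15}$$

*Step 2: a pointwise inequality.* Choose $0\le\chi\le1$ supported in the middle half of $\Lambda$, with Lipschitz constant at most $C/L$ and with $\sum\chi^2\ge cL^3$. Let $H'=H_{W'}$ be the torus operator, and put $U'=U+t_11_D$. On $\mathcal E$,
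$$H'\chi P+U'\chi P=\chi H_vP+[H_0,\chi]P-t_21_{\Lambda\setminus D}\chi P$$
has Hilbert–Schmidt norm at most $CL^{-1}\|1_\Lambda P\|_{HS}$.

Let $\eta=T/L$, where $T$ is a large constant, and let $\Pi=1_{[-\eta,\eta]}(H')$. Every vector $\phi$ satisfies $\|\phi\|^2\le\|\Pi\phi\|^2+2\|(H'-i\eta)^{-1}H'\phi\|^2$. Hence, on $\mathcal E$,
$$\|\chi P\|_{HS}^2\le\operatorname{Tr}(\chi\Pi\chi P)+4\operatorname{Tr}\big(\chi U'(A_1+A_2)U'\chi P\big)+CT^{-2}\|1_\Lambda P\|_{HS}^2.\tag{16}$$
Here we have put $\zeta=n^{1/2}\ge\eta$ and
$$A_1=(H'^2+\zeta^2)^{-1},\qquad A_2=(H'^2+\eta^2)^{-1}-A_1\ge0.$$

*Step 3: the three traces.* By Lemma 1, $\operatorname{Tr}\Pi\le CL^3\eta^3=CT^3$ on $\mathcal G'$. So (14) gives
$$\mathbb E\,1_{\mathcal E}\operatorname{Tr}(\chi\Pi\chi P)\le CT^3\lambda^{-1}|J|L^{3/2}.$$

On $\mathcal E$ we have $|U'_x|\le q_x$. By (12) and Cauchy–Schwarz, $\mathbb E[\,|P(y,x)|\mid v^1]\le C|J|/\lambda$. So (11) gives
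$$\mathbb E\,1_{\mathcal E}\operatorname{Tr}(\chi U'A_1U'\chi P)\le C\lambda^{-1}|J|L^3n.$$

On $\mathcal G'$, the bound on spectral measures in Lemma 1 gives
$$\operatorname{tr}A_2(x,x)\le\int\frac{\zeta^2\,d\mu_x'(E)}{(E^2+\eta^2)(E^2+\zeta^2)}\le C\zeta.$$
For $|t_1|\le1$ we have $U'A_2U'\le2UA_2U+2\cdot1_DA_21_D$. The right side is $\mathcal F$-measurable and supported in $D$, and its trace is at most $C\zeta\sum_xq_x^2$. Finite-range dependence and Jensen's inequality give $\mathbb E[q_x^2|D|^{1/2}]\le Cn(1+nL^3)^{1/2}$. By the first case of (14),
$$\mathbb E\,1_{\mathcal E}\operatorname{Tr}(\chi U'A_2U'\chi P)\le C\lambda^{-1}|J|L^3\zeta n(1+nL^3)^{1/2}\le C\lambda^{-1}|J|L^3n.$$

*Step 4: absorption.* By stationarity, $\mathbb E\|\chi P\|_{HS}^2\ge cL^3\nu(J)$ and $\mathbb E\|1_\Lambda P\|_{HS}^2=L^3\nu(J)$. Since $L^{-3/2}\le n$, (15), (16) and Step 3 give
$$c\,\nu(J)\le CT^{-2}\nu(J)+CT^3\lambda^{-1}n|J|.$$
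Fixing $T$ large enough proves (13). ∎

## 7. The lower bound in Theorem 1(a)

**Lemma 7.** *For fixed $x,y$, we have $(H_v-z)^{-1}(x,y)\to G_0(x,y)$ in probability as $\lambda\to0$, uniformly over $\operatorname{Im}z>0$, $|z|\le2\lambda^6$.*

*Proof.* Put $\eta=\lambda^6$. By Theorem 1(b), $\mathbb E\|G_v(s)\delta_x\|_{HS}^2\le C$ for $s\ge\eta$. Integrating the derivative in $s$ gives
$$\mathbb E|G_v(\eta)(x,y)-G_v(s)(x,y)|\le Cs.$$
For fixed $s$, the resolvent identity shows that $G_v(s)(x,y)\to(H_0-is)^{-1}(x,y)$ in probability. The latter tends to $G_0(x,y)$ as $s\to0$. This proves the claim for $z=i\eta$.

For general $z$, let $t$ be the mean of $v$ on the centred cube $Q$ of radius $\lceil\lambda^{-7}\rceil$. Its standard deviation is of order $\lambda^{23/2}$, and it is independent of $H^\perp=H_v-t1_Q$. Let $\psi_y$ be the restriction of $(H^\perp-i\eta)^{-1}\delta_y$ to the middle half of $Q$. With probability tending to one, $|t|\le\eta/2$. So, by the resolvent identity, $\|\psi_y\|$ is bounded in probability and $\psi_y(x)\to G_0(x,y)$ in probability.

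We have
$$(H_v-z)\psi_y=\delta_y+f_y(z),\qquad f_y(z)=(i\eta+t-z)\psi_y+g_y.$$
The boundary term $g_y$ is supported in $Q$ and independent of $t$, and $\|g_y\|\le\eta$ by (T2). It follows that
$$(H_v-z)^{-1}(x,y)=\psi_y(x)-\psi_x^*f_y(z)+f_x(\bar z)^*(H_v-z)^{-1}f_y(z).$$
The second term is $O(\eta)$ in probability. Expand the third term, and apply the second inequality of (T3) to the $t$-independent vectors $\psi_x,\psi_y,g_x,g_y$. This shows that it is $O(\eta^2\lambda^{-23/2})=O(\lambda^{1/2})$ in probability, uniformly in $z$. ∎

### Planting an instanton

Fix $\theta>0$. By Lemma 3 there is a potential $u$, supported in a cube $B$, with
$$\det(1+\Gamma_0u)=0,\qquad S\le\tfrac12\|u\|_2^2<(1+\theta/2)S.$$
Choose $\delta>0$ so that, for small $\lambda$, the Gaussian density of $v|_B$ lies in $[\rho_*^{1+\theta},\rho_*^{1-\theta}]$ on the set $\{\|w-u\|_\infty\le3\delta\}$.

For a matrix $\Gamma$ on $\ell^2(B;\mathbb C^2)$ and $w\in\mathbb R^B$, put
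$$p_{\Gamma,w}(t)=\det(1+\Gamma(w+t)).$$
If $\operatorname{Im}\Gamma\ge0$, this polynomial has no zero with $\operatorname{Im}t<0$, because $(w+t)^{-1}+\Gamma$ then has positive definite imaginary part. In particular it is not identically zero. If $\Gamma$ is Hermitian, all its zeros are real.

By Hurwitz's theorem there is $\delta'\in(0,\delta)$ such that
$$\|\Gamma-\Gamma_0\|\le\delta',\quad\|w-u\|_\infty\le2\delta'\quad\Longrightarrow\quad p_{\Gamma,w}\text{ has a zero with }|t|\le\delta.\tag{17}$$
Define the tube
$$\mathcal T=\Big\{u+w^\perp+t1_B:\ \textstyle\sum_Bw^\perp=0,\ \|w^\perp\|_\infty\le\delta',\ |t|\le2\delta\Big\}.$$

**Proof of the lower bound.** Let $\tilde v$ be an independent copy of $v$. Let $\tilde H$ have potential $\tilde v$ on $B$ and $v$ elsewhere. For $z$ as in Lemma 7 put $\Gamma=1_B(\tilde H-z)^{-1}1_B$. The event
$$\{\|\Gamma-\Gamma_0\|\le\delta',\ \|\tilde v|_B\|_\infty\le\delta'\}$$
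is independent of $v|_B$. By Lemma 7 it has probability at least $1/2$.

On this event, write $v|_B=u+w^\perp+t1_B\in\mathcal T$, and let $t_j$ be the zeros of $p=p_{\Gamma,\,u+w^\perp-\tilde v}$. The resolvent identity gives
$$\operatorname{Tr}1_B(H_v-z)^{-1}1_B=\frac{p'(t)}{p(t)}=\sum_j\frac1{t-t_j}.$$
All $t_j$ lie in the open upper half-plane, since $\operatorname{Im}\Gamma>0$. By (17), one of them satisfies $|t_j|\le\delta$. The segment $[-2\delta,2\delta]$ subtends an angle at least $\pi/2$ at that point. Hence
$$\int_{-2\delta}^{2\delta}\operatorname{Im}\operatorname{Tr}1_B(H_v-z)^{-1}1_B\,dt\ge\pi/2.$$
Integrate over $w^\perp$ and use the lower bound on the Gaussian density. We obtain
$$|B|\operatorname{Im}\int\frac{d\nu(E)}{E-z}\ge c\rho_*^{1+\theta}.$$
Take $\theta=\varepsilon/2$ and let $\operatorname{Im}z\downarrow0$. This gives $\rho_\lambda(E)\ge\rho_*^{1+\varepsilon}$ for almost every $|E|\le\lambda^6$, and completes the proof of Theorem 1. ∎

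## 8. The spectral localizer

In this section $\eta=\sqrt\kappa$.

### Proof of Theorem 2(a)

We may assume $\varepsilon<1/4$. We have $\eta\ge\rho_*^{(1-\varepsilon)/2}$. Use the decomposition of Section 5 with $L\asymp\lambda^{-3}/\eta$, and take $m$ from Lemma 4. On $\mathbb Z^3$, let $h=H_v/\eta$, and let $h_e$ have symbol $m\cdot\sigma/\eta$. Put
$$\ell=\mathcal L_\kappa/\eta=\eta(\gamma\cdot X)\Sigma_1-h\Sigma_3,\qquad\ell_e=\eta(\gamma\cdot X)\Sigma_1-h_e\Sigma_3.$$

*Step 1: the effective localizer.* This is the argument of [SS, Si], which needs only that $m$ is Lipschitz. In Fourier space,
$$\ell_e^2=-\kappa\Delta+\kappa^{-1}|m|^2+V(\nabla m),$$
where the matrix $V$ is linear in $\nabla m$.

Let $O_j$ be the operator on $\mathbb R^3$ obtained by replacing $m$ with $\nabla d(k_j)(k-\tilde k_j)$. By scaling and the singular value decomposition, $O_j$ is unitarily equivalent to
$$\sum_{i=1}^3(-\partial_i^2+b_i^2x_i^2+b_iT_i),\qquad T_i=\pm\gamma_i\sigma_i\Sigma_2,$$
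where the $b_i$ are the singular values of $\nabla d(k_j)$. The $T_i$ are commuting involutions on $\mathbb C^8$, and every nonempty product of distinct ones is traceless. So each of the eight sign patterns occurs once. Thus $O_j$ has a simple eigenvalue $0$, and its next eigenvalue is $2\min_ib_i$.

On the ball of radius $\varrho$ about $\tilde k_j$, the form of $\ell_e^2$ lies between $(1-\delta_1)O_j-\delta_1$ and $(1+\delta_1)O_j+\delta_1$, with $\delta_1=C(\varrho+\lambda)$. Outside the balls of radius $\varrho/2$ it is at least $c\varrho^2/\kappa-C$. The IMS localization error is $O(\kappa/\varrho^2)$.

Apply the min-max principle, using cut-off oscillator eigenfunctions for the upper bounds. Let $\lambda,\kappa\to0$ and then $\varrho\to0$. The first $I$ eigenvalues of $\ell_e^2$ tend to $0$, and the next one tends to $2b_*$.

*Step 2: comparison of the Hamiltonians.* Put $g=(h-i)^{-1}$ and $g_e=(h_e-i)^{-1}$. Fix $T\ge1$, and let $\chi=\chi_0(\eta X/T)$, where $0\le\chi_0\le1$ is smooth, compactly supported, and equal to $1$ on the unit ball. We claim that
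$$\|\chi(g-g_e)\|\le2/T+o(1)\quad\text{in probability}.\tag{18}$$

By (T2), $\chi g$ equals the torus operator $\eta\chi G_v(\eta)$ up to a negligible error. By Lemma 6 and (10), we may replace $G_v$ by $G_W$, since $\eta L^3n/\lambda\le C\lambda^{-10}n/\eta^2\to0$.

Next, (3) and Proposition 5 give
$$\mathbb E\|\delta_x^*(G_W(s)^2-\mathbb EG_W(s)^2)\|_{HS}^2\le C\lambda^2\,\mathbb E\big[b(s)^2\max_ya_y(s)^2\big]\le C\lambda^2/s.$$
Write $G_W(\eta)=G_W(T\eta)-i\int_\eta^{T\eta}G_W(s)^2\,ds$. The first term contributes at most $2/T$ to $\eta\|\chi(G_W(\eta)-\mathbb EG_W(\eta))\|$. The expected contribution of the integral is at most
$$C\eta\lambda(T/\eta)^{3/2}\int_\eta^{T\eta}s^{-1/2}\,ds\le C\lambda T^2.$$

Finally, let $\hat G$ be the resolvent at $i\eta$, on $\mathbb Z^3$, for the periodic extension of $W$. By (T2), $\chi\mathbb EG_W$ and $\chi\mathbb E\hat G$ differ negligibly. The symbol of $\mathbb E\hat G$ equals $\bar G$ on $\Lambda^*$. It is $C\eta^{-2}$-Lipschitz, because $\|[X_j,\hat G]\|\le C\eta^{-2}$. The symbol $(m\cdot\sigma-i\eta)^{-1}$ is also $C\eta^{-2}$-Lipschitz. Lemma 4 therefore gives
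$$\|\eta\mathbb E\hat G-g_e\|\le C\big(\lambda+(\eta L)^{-1}\big).$$
This proves (18).

*Step 3: comparison of the localizers.* The commutators $[\eta X_j,h]$ are uniformly bounded. Hence
$$\|\ell\psi\|^2\ge\|\eta|X|\psi\|^2+\|h\psi\|^2-C\|\psi\|^2.$$
For $\mathcal R=(\ell-i)^{-1}$ and for its adjoint, this gives $\|(h\pm i)\mathcal R\|\le C$ and $\|(1-\chi)\mathcal R\|\le C/T$. The same holds for $h_e$ and $\mathcal R_e=(\ell_e-i)^{-1}$. We also have the identity
$$\chi\mathcal R-\mathcal R_e\chi=-\mathcal R_e(h_e-i)\,\Sigma_3\,(\chi g-g_e\chi)\,(h-i)\mathcal R.$$
The symbol of $g_e$ is $C/\eta$-Lipschitz, so the Fourier representation of $\chi_0$ gives $\|[\chi,g_e]\|\le C/T$.

With (18) we conclude that $\|\mathcal R-\mathcal R_e\|\le C/T+o(1)$ in probability. Since $T$ is arbitrary, this norm tends to zero in probability. The singular values of $\mathcal R$ are $(1+\mathsf s_j^2)^{-1/2}$, so Step 1 completes the proof. ∎

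### Proof of Theorem 2(b)

We find many tuned instantons near the origin. Take $u,B,\delta',\mathcal T$ from Section 7, with $0<\theta<\min(0.01,a-1)$. Fix $\epsilon\in(0,1)$, and put
$$s=\epsilon\eta\ge\epsilon\rho_*^{0.55},\qquad\eta_1=\rho_*^{0.3},\qquad\eta_2=\rho_*^{0.4}.$$
Let $x$ range over a fixed sublattice on which the translates $B_x=x+B$ are disjoint. Let $\tilde H_x$ have potential $\tilde v$ on $B_x$ and $v$ elsewhere. Let $\hat H_x$ be obtained from $\tilde H_x$ by setting the potential to zero at distance greater than $\lambda^{-3}/\eta_1$ from $x$. Define the Hermitian matrix
$$\Gamma_x=1_{B_x}\hat H_x(\hat H_x^2+\eta_1^2)^{-1}1_{B_x}.$$

*Step 1: tuned sites exist.* Let $E_x$ be the event that:

- $\|\Gamma_x-\Gamma_0\|\le\delta'$ and $\|\tilde v|_{B_x}\|_\infty\le\delta'$;
- $v|_{B_x}\in\mathcal T$, and $p_{\Gamma_x,\,v-\tilde v}$ has a zero in $[-s,s]$.

The first condition is independent of $v|_{B_x}$. It has probability at least $1/2$, by Lemma 7 and (T2).

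Condition on everything except $v|_{B_x}$. On each line in the direction $1_B$ the determinant has at most $2|B|$ zeros. So the conditional probability of $E_x$ is at most $C\rho_*^{1-\theta}s$. When the first condition holds, (17) provides a real zero in the middle half of each line of the tube. Hence $\mathbb P(E_x)\ge c\rho_*^{1+\theta}s$.

For $y\ne x$, the conditional bound gives
$$\mathbb P(E_x\cap E_y)\le C\rho_*^{1-\theta}s\;\mathbb P(v|_{B_y}\in\mathcal T)\le C\rho_*^{1-3\theta}\,\mathbb P(E_x).$$
Each $E_x$ is independent of $E_y$ for all but $C\lambda^{-9}\rho_*^{-0.9}$ sites $y$.

Let $Z$ count the events $E_x$ that occur in a cube of side $c_1/\eta$, with $c_1>0$ fixed. Then $\operatorname{Var}Z\le2\mathbb EZ$ and $\mathbb EZ\ge c\rho_*^{1+\theta-a}\to\infty$. So $Z\ge\mathbb EZ/2$ with probability tending to one.

*Step 2: most tuned sites have a typical background.* Let $\tilde\mu(J)=\operatorname{Tr}1_{B_x}1_J(\tilde H_x)$, which has mean $|B|\nu(J)$. Let $N_x$ be the event that
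$$\int\frac{\eta_1^2|E|\,d\tilde\mu}{(E^2+\eta_1^2)(E^2+\eta_2^2)}\le s,\qquad\int\frac{\eta_2^4\,d\tilde\mu}{(E^2+\eta_2^2)^2}\le s^2.\tag{19}$$
By Theorem 1(b), the two integrals have means $O(\eta_1^2|\log\eta_1|)$ and $O(\eta_2^3)$. Hence $\mathbb P(N_x^c)\le\rho_*^{0.04}$.

The event $N_x$ does not depend on $v|_{B_x}$, so $\mathbb P(E_x\setminus N_x)\le C\rho_*^{0.04-2\theta}\,\mathbb P(E_x)$. By Markov's inequality and Step 1, the cube contains a site where $E_x\cap N_x$ holds, with probability tending to one.

*Step 3: quasimodes.* At such a site put $w=(v-\tilde v)1_{B_x}$. There are $|t|\le s$ and a unit vector $\phi$ supported in $B_x$ with $\phi+(w+t)\Gamma_x\phi=0$. In particular $\|\Gamma_x\phi\|\ge c$. Set
$$\psi=\tilde H_x(\tilde H_x^2+\eta_2^2)^{-1}\phi.$$
The first bound in (19) and (T2) give $1_{B_x}\psi=\Gamma_x\phi+O(s)$. Hence $\|\psi\|\ge c$. By the second bound in (19),
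$$H_v\psi=\phi+w\psi-\eta_2^2(\tilde H_x^2+\eta_2^2)^{-1}\phi=O(s).$$
The constants in this step do not depend on $\epsilon$. By (T2), we may cut $\psi$ off at distance $\lambda^{-3}/\eta_2=o(1/\eta)$ from $x$, with a negligible error.

Given $j$, choose $j$ cubes of side $c_1/\eta$, at mutual distances at least $c_1/\eta$, inside the ball $\{|x|\le\epsilon/\eta\}$. With probability tending to one, each of them supplies such a vector $\psi$. Tensor these vectors with a fixed unit vector in $\mathbb C^2\otimes\mathbb C^2$. They satisfy
$$\|\mathcal L_\kappa\psi\|\le(2\kappa\epsilon/\eta+Cs)\|\psi\|\le C\epsilon\sqrt\kappa\,\|\psi\|.$$
They have disjoint supports, and so do their images under $\mathcal L_\kappa$. By the min-max principle, $\mathsf s_j\le C\epsilon$. Since $\epsilon$ is arbitrary, the theorem follows. ∎
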